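\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\smallskipamount
\newtheorem{lemma}{Lemma}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\vp{\varphi}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cS{\mathcal S}

\begin{document}
\title{On extended states for a random divergence form operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In dimension $d\geq 3$, the operator $\nabla^*a\nabla$ with i.i.d.\ uniformly elliptic conductances is shown to have absolutely continuous spectrum at low energy, whatever the contrast.
\end{abstract}
\maketitle

\section{Introduction and Statement}

Attach to the edges of $\Z^d$ i.i.d.\ conductances satisfying
\[
0<a_-\leq a_e\leq 1 \tag{1.1}
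\]
and form on $\ell^2(\Z^d)$ the operator
\[
L=\nabla^*a\nabla . \tag{1.2}
\]
By homogenization, a wave of small frequency $\sqrt E$ travels for many wavelengths as in a uniform medium. This leaves open whether, at fixed $E$, multiple scattering eventually localizes it. The prediction \cite{JSS} is that for $d\geq 3$ it does not. We establish this.

\medskip\noindent
{\bf Theorem.} {\it Let $d\geq 3$ and assume (1.1), with any $a_->0$.

(i) If the law of $a_e$ has a bounded density, there is $E_0>0$ such that almost surely the spectrum of $L$ contains $(0,E_0)$ and is purely absolutely continuous there.

(ii) For an arbitrary law, the essential support of the absolutely continuous spectrum almost surely contains, up to a null set, a deterministic set $\mathcal A$ satisfying
\[
\big|[0,E]\setminus\mathcal A\big|=O(E^m)\quad\text{as } E\to0,\ \text{ for every } m. \tag{1.3}
\]}

\noindent{\bf Remarks}

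\begin{enumerate}
\item The operator is that of Bourgain \cite{B}, with one variable per edge rather than per site. His paper and its sequels \cite{KL,D} describe the averaged inverse, which is the case $E=0$. For $E>0$, homogenization yields lower bounds on the localization length \cite{DG}. We know of no earlier proof of continuous spectrum for (1.2), even at small contrast.

\item For the Anderson model at weak disorder, diffusion somewhat beyond the kinetic time is proved in \cite{ESY,BDH}. The recent preprint \cite{O} obtains absolutely continuous spectrum for a weak, uniformly distributed potential. We know only its statement and do not use it; some ideas below may also occur there. The additional difficulty in (1.2) is that the disorder is not weak. Nearby edges interact at order one through their static dipole fields, while the radiation damping of an edge is only $E^{d/2}$. We remove this near field by passing to a partially averaged inverse, in the spirit of \cite{B}.

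\item We give absorbing complex values to the unrevealed edges, as in the coherent potential approximation \cite{So}, and reveal them one at a time. The transmission probabilities between these edges form a resistor network, as for the probes of \cite{Bu}. On average, revealing an edge is a step of Gaussian elimination in that network, and we control the noise by a matrix martingale, as in \cite{KS}. Flows that lower the absorption are familiar from random matrices, see \cite{YY}. We also borrow block averaging from \cite{Ba}, the use of $\ell^4$ bounds in self-consistent equations from \cite{BDH}, the treatment of rare regions from \cite{FS,SZ,MT}, and the passage to pure absolute continuity from \cite{SW,JL}.
\end{enumerate}

Sections 2--4 contain the inductive step. Sections 5--7 provide the starting point, and Section 8 takes the induction to all scales. We assume that $a_e$ is not a.s.\ constant.

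\section{Systems with leads}

Let $N$ be a large parameter. A quantity is {\it polynomial} if it is $O(N^D)$ for a fixed $D$, and {\it negligible} if it is $O(N^{-D})$ for all $D$. {\it With high probability} means outside an event of probability $N^{-D}$, with $D$ prescribed in advance. The symbol $o(1)$ is uniform once these exponents are fixed. Spatial distances are in the sup norm. A matrix has {\it range} $\ell$ if its entries are bounded by a polynomial times $\exp(-|x-y|\log^2N/\ell)$.

A {\it system} consists of a torus $\T=(\Z/S\Z)^d$ of dyadic side, a set $X$ of {\it leads} located at points of $\T$, independent real random variables $(\xi_x)_{x\in X}$, and an invertible matrix on $\ell^2(\T)$,
\[
A=A_0+\sum_{x\in X}\zeta_x\vp_x\vp_x^T,\qquad \gamma_x:=-\Im\zeta_x>0. \tag{2.1}
\]
Here $A_0$ is real symmetric, the $\vp_x$ are real, and $S$, $|X|$, $|\zeta_x|$ are polynomial. Let $\Phi$ have columns $\vp_x$ and put $G=\Phi^TA^{-1}\Phi$. Let $g$ be the off-diagonal part of $G$, with columns $g_x$. The matrix $G$ is symmetric, and
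\[
\Im A^{-1}=A^{-1}\Phi\gamma\Phi^T(A^{-1})^*,\qquad \Im G=G\gamma G^*. \tag{2.2}
\]
To {\it close} the lead $z$ is to replace $\zeta_z$ by $\xi_z$ and remove $z$ from $X$. With $v_z=\xi_z-\zeta_z$, the effect is
\[
A^{-1}\mapsto A^{-1}-t_zA^{-1}\vp_z\vp_z^TA^{-1},\qquad t_z=\frac{v_z}{1+v_zG_{zz}}. \tag{2.3}
\]
Fix a normalization $0<\lambda\leq1$ and define
\[
c_{xy}=\lambda^{-2}\gamma_x\gamma_y|g_{xy}|^2,\qquad m_x=\sum_yc_{xy},\qquad q_{xy}=\lambda^2g_{xy}^2. \tag{2.4}
\]
From (2.2) and the imaginary part of $t_z^{-1}=v_z^{-1}+G_{zz}$ we get
\[
\begin{aligned}
\lambda^2m_z&=\gamma_z\big(\Im G_{zz}-\gamma_z|G_{zz}|^2\big),\\
\lambda^2m_z|t_z|^2&=\gamma_z\big(\gamma_z-\Im t_z-2\gamma_z\Re(t_zG_{zz})\big).
\end{aligned}\tag{2.5}
\]
In the main example, $X$ is the set of edges where a coefficient field $\sigma$ is not real, and
\[
A=\nabla^*\sigma\nabla-E,\quad \vp_x=\lambda^{-1/2}\nabla^*\delta_x,\quad \zeta_x=\lambda\sigma_x,\quad \xi_x=\lambda a_x. \tag{2.6}
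\]

The inductive hypothesis involves a constant $K$, on which constants $C$ may depend, and an exponent $\alpha>0$, small in terms of $K$ and $d$. Let $M$ be the power of $4$ in $[N^\alpha,4N^\alpha)$. Let
\[
N^{-1/100}\leq\theta\leq N^{-1/1000},\qquad \log N\leq\Lambda\leq N^\varepsilon,
\]
with $\Lambda$ dyadic and $\varepsilon$ small in terms of $\alpha$ and the exponents $D$. Partition $\T$ into {\it cells} of dyadic side $\ell\leq S/N$; each will contain about $n$ leads. Write $x\sim y$ if the cells of $x$ and $y$ coincide or touch. A {\it weight} is a function $w>0$ such that $\log w$ has Lipschitz constant at most $(\Lambda nN^2\ell)^{-1}$. For a real symmetric matrix $\nu$ on $X$, put $\cN_\nu u(x)=\sum_y\nu_{xy}(u_x-u_y)$ and
\[
\cE^w_\nu(u)=\frac12\sum_{x,y}\sqrt{w_xw_y}\,\nu_{xy}(u_x-u_y)^2,\qquad
\cD^w(u)=\frac1n\sum_{x\sim y}w_x(u_x-u_y)^2. \tag{2.7}
\]
We omit $w$ when $w=1$. The system is {\it good} if
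\begin{itemize}
\item[(G1)] $\lambda^{-2}\gamma_x$, $\Im G_{xx}$ and $m_x$ lie in $[K^{-1},K]$, and $|v_x|,|t_x|\leq K\lambda$;
\item[(G2)] each cell contains between $n/K$ and $Kn$ leads, and $\lambda^2n\geq N^{1/4}$;
\item[(G3)] $A_0$ and $\Phi$ have range $\ell$, and $A^{-1}$ has range $\Lambda\ell$;
\item[(G4)] $\cD^w\leq\Lambda\cE^w_c$ for all weights $w$;
\item[(G5)] $\lambda^{1/2}\|g_x\|_4\leq\Lambda\theta$ and $\|q\|\leq\Lambda M^{-3/4}$;
\item[(G6)] $|\E t_x|\leq\Lambda\theta^2\lambda^2$.
\end{itemize}
It is {\it almost good} if this holds with $\theta^{5/4}$ in place of $\theta^2$ in (G6). By (2.2) and (G1),
\[
\|G\|+\|g\|\leq C\lambda^{-2},\qquad \|G\delta_x\|_2\leq C\lambda^{-1},\qquad |1+v_xG_{xx}|\asymp1. \tag{2.8}
\]
Let $Q$ run over the dyadic cubes of a given side $\ell_1\in[\ell,N\ell]$, and let $u_Q$, $w_Q$ be means over $X\cap Q$. By (G2) and the Poincar\'e inequality on the lattice of cells,
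\[
\sum_Qw_Q\sum_{x\in X\cap3Q}|u_x-u_Q|^2\leq C(\ell_1/\ell)^2\cD^w(u). \tag{2.9}
\]

Our conclusions will hold with $K+O(M^{-1/10})$ and $\Lambda N^{o(1)}$ in place of $K$ and $\Lambda$. Since $\log N$ will grow geometrically, $K$ stays bounded and $\Lambda\leq N^\varepsilon$ persists. These changes are left implicit.

\section{Three deterministic lemmas}

\begin{lemma}
Let $A$ have range $\ell\leq\ell_1$. Suppose that for each site $x$ there is a polynomially bounded $u_x$, supported within $\ell_1$ of $x$, with $Au_x-\delta_x$ negligible. Then $A^{-1}$ exists and has range $2\ell_1\log^2N$. This applies in particular if $A^{-1}$ is polynomial, and negligible beyond distance $\ell_1$.
\end{lemma}

\begin{proof}
If $U$ has columns $u_x$, then $\sum_y|(AU-1)_{yx}|e^{|x-y|/2\ell_1}\leq\frac12$ for all $x$. Invert $AU$ by the Neumann series.
\end{proof}

\begin{lemma}
Assume (G2). If $\nu$ has range $M\ell$ and $\|\nu\|+\|\nu1\|_\infty\leq\theta^{1/2}$, then $|\cE_\nu^w|\leq M^{-1}\cD^w$.
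\end{lemma}

\begin{proof}
Entries with $|x-y|>M\ell$ contribute a negligible multiple of $\cD^w$, and we discard them. Let $\cN$ be the operator of the form $\cE_\nu^w$. A row has at most $CnM^d$ entries, and on it $w$ varies by a factor $1+O(M/(nN^2))$. Hence
\[
|\langle f,\cN f'\rangle|\leq C\theta^{1/2}\|\sqrt wf\|_2\|\sqrt wf'\|_2 .
\]
Write $u=\bar u+u'$, where $\bar u=u_Q$ on each cube $Q$ of side $M\ell$. Since $\cN1=0$, we have $\cN\bar u=\cN(1_{3Q}(\bar u-u_Q))$ on $Q$, and
\[
\langle\bar u,\cN\bar u\rangle=-\tfrac12\sum_{Q,Q'}\langle1_Q,\cN1_{Q'}\rangle(u_Q-u_{Q'})^2 .
\]
By (2.9), each term of $\langle\bar u+u',\cN(\bar u+u')\rangle$ is $O(\theta^{1/2}M^2)\cD^w(u)$.
\end{proof}

Two systems with the same $X$ and $\xi$ are {\it $\delta$-close} if, for all $x,y$,
\[
|G'_{xy}-G_{xy}|\leq\delta,\qquad \|(G'-G)\delta_x\|_2\leq\delta/\lambda,\qquad |\zeta'_x-\zeta_x|\leq\delta\lambda^2.
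\]

\begin{lemma}
(i) A system which satisfies (G3) and is $\Lambda\theta^{5/4}$-close to an almost good system is almost good.

(ii) An almost good system becomes good after a bounded number of {\rm adjustments} $\zeta\mapsto\zeta+\E t$.
\end{lemma}

\begin{proof}
(i) Let $\delta=\Lambda\theta^{5/4}$. By (2.3), (2.5) and (2.8), $t_x$ changes by $O(\delta\lambda^2)$ and $m_x$ by $O(\delta)$. By interpolation, $\lambda^{1/2}\|g_x'-g_x\|_4\leq\delta$. The rows of $c'-c$ and $q'-q$ have $\ell^1$ norm $O(\delta)$. This gives (G5), and (G4) follows from Lemma 2.

(ii) Put $e=\lambda^{-2}\E t$. The resolvent series for one adjustment converges with ratio $C\|e\|_\infty$, and the new system is $C\|e\|_\infty$-close to the old one. Truncating the series after $\log N$ terms and using Lemma 1 gives (G3), so (i) applies.

The entry $G_{xx}$ changes by $-\lambda^2G_{xx}^2e_x-(qe)_x+O(\|e\|_\infty^2)$. Since $dt=(1-tG)^2dv-t^2dG$, the change in $t_x$ is
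\[
-\lambda^2(1-2t_xG_{xx})e_x+t_x^2(qe)_x+O(\lambda^2\|e\|_\infty^2).
\]
So the new $e$ is $\tilde qe+O(\|e\|_\infty^2)$, where $\tilde q=\operatorname{diag}(\lambda^{-2}\E t^2)q$ is bounded on $\ell^\infty$. After $j$ adjustments it is $\tilde q^je+O_j(\|e\|_\infty^2)$. Finally $\|\tilde q^je\|_\infty\leq|X|^{1/2}M^{-j/2}$ by (G5), and a large fixed $j$ gives (G6).
\end{proof}

\section{Closing leads at random}

We keep a set $Y$ of about $|X|/M$ leads and close the others. We require
\[
\pi(Y)=\big(1+O(M^{-1/10})\big)/M \tag{4.1}
\]
whenever $\pi$ is the uniform measure on the leads of a cell, or one of the measures $c_{x\cdot}/m_x$. We also require
\[
\lambda^2\sum_{y\in Y}|g_{xy}|^4\leq 2M^{-1/2}(\Lambda\theta)^4\qquad(x\in Y). \tag{4.2}
\]

\begin{lemma}
Let the system be good. Let $k\geq0$ be a symmetric matrix on $X$ with zero diagonal and row sums $O(M^{9/10})$. Mark each lead independently with probability $1/M$. Let $Y$ consist of the marked $x$ with $\sum_{y\ \rm marked}k_{xy}<1$. Then (4.1) holds with high probability. For $k=M^{1/2}(\Lambda\theta)^{-4}\lambda^2|g|^4$, (4.2) holds as well.
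\end{lemma}

\begin{proof}
The atoms of $\pi$ are at most $M^{-10}$, by (G2) and (G5). Let $\chi_x$ be the marks. Then $\pi(Y)$ differs from $\sum\pi_x\chi_x$ by at most $\sum\pi_xk_{xy}\chi_x\chi_y$, whose mean is $O(M^{-11/10})$. In both sums each mark has influence at most $2M^{-9}$, and the influences add up to at most $2M$. By the bounded differences inequality, both sums are within $M^{-3}$ of their means. The last assertion is immediate.
\end{proof}

\begin{lemma}
In a good system, let $Y$ satisfy (4.1), (4.2), and close $X\setminus Y$. With high probability the entries of $G$ on $Y$ change by at most $\theta$, and the new system is almost good with
\[
\begin{gathered}
N'=MN,\qquad \ell'=M^{1/2}\ell,\qquad n'=M^{d/2-1}n,\\
\theta'=\max\big(M^{-1/32}\theta,(N')^{-1/100}\big).
\end{gathered}\tag{4.3}
\]
\end{lemma}

\begin{proof}
Condition (G2) follows from (4.1), because $d\geq3$. In the rest of the proof we write $\theta$ for $\Lambda\theta$ and put $\theta_1=\theta^{9/10}$. We take $\alpha$ so small that all powers $M^C$ below are at most $\theta^{-1/100}$.

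Close the leads of $X\setminus Y$ at independent exponential times of rate one. With high probability this is over by a time $O(\log N)$. Let $X_s$ be the set of leads at time $s$, let $B_s=X_s\setminus Y$, and let $P_s(x,y)=c_s(x,y)/m_s(x)$. Stop the process at the first failure of
\[
|G_s(x,y)-G_0(x,y)|\leq\theta^{3/2},\qquad\lambda^{1/2}\|g_x\|_4\leq M\theta\qquad(x,y\in X_s), \tag{4.4}
\]
or of a bound established in an earlier step. We will improve both inequalities, so that with high probability the process is never stopped.

Under (4.4), (G1) holds with $K+o(1)$, the matrix $\bar t=\operatorname{diag}(1_{B_s}\E t)$ has norm $O(\theta^{3/2}\lambda^2)$, and $c_{xy}\leq CM^2\theta^2$. Write $[f]=\operatorname{diag}f$. By (2.2) and (2.8),
\[
\|[g_z]G\|^2\leq C\lambda^{-2}\|[g_z]\Im G\,[\bar g_z]\|_{HS}\leq C\lambda^{-3}\|g_z\|_4^2\leq C\lambda^{-4}M^2\theta^2, \tag{4.5}
\]
and the same bound holds for $[g_z]g$.

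We use Freedman's inequality for matrices \cite{T} in the following form. Consider a martingale of polynomial dimension, with jumps of norm at most $\delta$, whose two predictable quadratic variations grow at rate at most $\delta^2$. With high probability it stays below $\delta\log^2N$ for a time $O(\log N)$.

\smallskip\noindent{\it Step 1. The network.}
Closing $z$ adds $c_{xz}c_{zy}/m_z+\nu^z_{xy}$ to $c_{xy}$, where
\[
\nu^z_{xy}=-2\lambda^{-2}\gamma_x\gamma_y\Re(t_zg_{xz}\bar g_{xy}g_{zy})+\beta_zc_{xz}c_{zy},\qquad
\beta_z=\frac{\lambda^2|t_z|^2}{\gamma_z^2}-\frac1{m_z}. \tag{4.6}
\]
By (2.5), $|\beta_z|\leq C$ and $|\E\beta_z|\leq C\theta^{3/2}$. Extend $\nu^z$ by zero on the diagonal and on closed leads, and let $\nu_s$ be the sum of these matrices up to time $s$. For any polynomial family of functions $|f|\leq1$ fixed at time $0$, we claim
\[
\|\nu_s\|+\|\nu_sf\|_\infty\leq\theta_1. \tag{4.7}
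\]
The drift has rows of $\ell^1$ norm $O(\theta^{3/2})$, since $\lambda^2\|g_x\|_2\|g\bar tg_x\|_2\leq C\theta^{3/2}$. Up to bounded factors, the first term of (4.6) is the real part of $\lambda^3[g_z]\bar g[g_z]$. By (4.5) its variation rate is at most
\[
C\lambda^6\max_z\|[g_z]g\|^2\,\Big\|\sum_z[|g_z|^2]\Big\|\leq CM^2\theta^2 .
\]
Its contribution to $(\nu_sf)_x$ has rate at most $C\lambda^6\|[g_x]g\|^2\|g_x\|_2^2\leq CM^2\theta^2$. For the second term of (4.6), both rates are $O(\max c_{xy})$. These estimates also bound the squared jumps, and (4.7) follows.

The jump of $q_{xy}$ is $-2\lambda^2t_zg_{xz}g_{xy}g_{zy}+\lambda^{-2}t_z^2q_{xz}q_{zy}$. The same estimates give, on $X_s$,
\[
\|q_s-q_0\|\leq\theta_1+C\int_0^s\|q_{s'}\|^2ds'.
\]
So $\|q_s\|\leq2\Lambda M^{-3/4}$ throughout. On $Y\times Y$ we have $\|q_0\|\leq C/M$ by (4.1). The final $q$ therefore has norm $O(1/M)$, as required.

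\smallskip\noindent{\it Step 2. Rows.}
Closing $z$ changes $\cN_cf(x)$, for $x\neq z$, by
\[
\frac{c_{xz}}{m_z}\cN_cf(z)+\cN_{\nu^z}f(x). \tag{4.8}
\]
For $f$ as in (4.7), the function $u_s=m_s^{-1}\cN_{c_s}f$ thus satisfies
\[
u_s(x)=u_0(x)+\int_0^s\sum_{z\in B_{s'}}P_{s'}(x,z)u_{s'}(z)\,ds'+O(\theta_1). \tag{4.9}
\]
Taking $f=1_Y$, we see that $P_s(x,Y)$ also obeys (4.9). For this function, let $y_s$ be the minimum over $X_s$ of the right side without its error term. It is nondecreasing, $y_0\geq1/(2M)$, and $\dot y\geq y(1-y)-C\theta_1$. Now $b_s:=\max_xP_s(x,B_s)\leq1-y_s+C\theta_1$. Dividing the differential inequality by $y$ and integrating gives
\[
\int b_s\,ds\leq\log M+C,\qquad\text{hence}\qquad \|u_s\|_\infty\leq CM(\|u_0\|_\infty+\theta_1). \tag{4.10}
\]

\noindent{\it Step 3. Entries.}
The jump of $G_{xy}$ is $-t_zg_{xz}g_{zy}$. Its variation rate is at most $C\lambda^2\|g_x\|_4^2\|g_y\|_4^2\leq CM^4\theta^4$. Its drift is at most $Cb_s(\theta^2+\max|G_s-G_0|)$. By (4.10) and Gronwall's lemma, $|G_s-G_0|\leq M^C\theta^2$. This improves the first half of (4.4), and gives (G1) and the required bound on $\E t$.

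\smallskip\noindent{\it Step 4. The range.}
Let $\ell_1=\Lambda\ell M^{1/2}\log^3N$. For a lead $x_0$ take
\[
f=\big(1+M\log N\,(1-P_0)\big)^{-1}1_{\{|x-x_0|>\ell_1/2\}} .
\]
Then $0\leq f\leq1$ and $|u_0|\leq(M\log N)^{-1}$. Carne's bound \cite{C} for a chain reversible with respect to $m$ reads $P^j(x,y)\leq2\sqrt{m_y/m_x}\,e^{-\operatorname{dist}(x,y)^2/2j}$, with the graph distance. Apply it after suppressing the jumps longer than $\Lambda\ell$. It shows that $f(x_0)$ is negligible, and that $1-f$ is negligible beyond distance $\ell_1$ from $x_0$. By (4.10), each row of $P_s$ has mass $O(1/\log N)$ beyond distance $\ell_1$.

Fix a large integer $j$. Put $\omega_{xy}=(1+|x-y|/(j\ell_1))^j$ and $F=\lambda^2\sum\omega_{xy}|g_{xy}|^2$. We have $\omega_{xy}\leq2^j\max(\omega_{xz},\omega_{zy})$, and $2^j$ may be replaced by $3$ if $x$ or $y$ is within $\ell_1$ of $z$. So the terms quadratic in $t_z$ contribute at most $C(1+2^j/\log N)F$ to the drift of $F$.

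For the linear terms, split $g=\sum g^i$ by smooth dyadic cutoffs in $x-y$. Each partial sum $g^{\leq i}$ is a superposition of conjugates of $g$ by modulations, so $\|g^{\leq i}\|\leq C\|g\|$. In
\[
g\bar tg=\sum_i\big(g^i\bar tg^{\leq i}+g^{<i}\bar tg^i\big)
\]
the $i$-th term is supported in $|x-y|\leq C2^i$ and has Hilbert--Schmidt norm at most $C\theta^{3/2}\|g^i\|_{HS}$. The linear terms thus contribute $O_j(\theta^{3/2}\log N)F$. Hence $e^{-Cs}F$ is a supermartingale, and $F$ stays polynomial, with an exponent independent of $j$. As $j$ is arbitrary, $g$ is negligible beyond a distance $\ell_2=N^{o(1)}\ell_1$.

Now let $x_0$ be any site and $\psi=\Phi^TA^{-1}\delta_{x_0}$. Let $\omega_y=\min(e^{|y-x_0|/\ell_2},N^j)$. Decomposing $g$ into blocks of side $\ell_2$ gives $\|\omega^{1/2}g\,\omega^{-1/2}\|\leq C\lambda^{-2}$, and also $c\,\omega\leq C\omega$. So the drift of $\sum_{y\in X_s}\omega_y|\psi_y|^2$ is at most $C$ times this sum, which stays polynomial independently of $j$. Summing the increments (2.3), we find that $A^{-1}$ is polynomial, and negligible beyond $\ell_2\log^2N$. By Lemma 1 it has range $N^{o(1)}\Lambda\ell'$ at all times. This gives (G3), and $\nu_s$ has range $M\ell$.

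\smallskip\noindent{\it Step 5. The Poincar\'e inequality.}
Extend a function $u$ on $X_s$ to $\tilde u$ on $X$, backwards in time, by requiring $\cN_c\tilde u(z)=0$ just before $z$ is closed. The bonds at $z$ then have the same unweighted energy as the bonds $c_{xz}c_{zy}/m_z$ which replace them. With a weight, the two energies differ by a factor $1+O(M/(nN^2))$, up to negligible tails. By (2.9) their sum over $z$ is at most $CnM^{d+2}\cD^w(\tilde u)$. Thus
\[
\cE^w_{c_s}(u)=\cE^w_{c_0}(\tilde u)+\cE^w_{\nu_s}(\tilde u)+O(N^{-1})\cD^w(\tilde u).
\]
By Lemma 2, and by (4.8),
\[
\cD^w(\tilde u)\leq2\Lambda\cE^w_{c_s}(u),\qquad \cN_{c_s}u=(\cN_{c_0}+\cN_{\nu_s})\tilde u\ \text{ on } X_s. \tag{4.11}
\]
Split $\tilde u$ into its means over the old cells and a remainder. An old cell contains about $n/M$ points of $Y$, and the Poincar\'e constant of a cube of side $3M^{1/2}$ in the lattice of cells is $O(M)$. So the form $\cD^w$ of the new system, evaluated at $u$, is at most $C\cD^w(\tilde u)$. This proves (G4). The same splitting gives $\|\tilde u\|_2^2\leq CM(\|u\|_2^2+\cD(\tilde u))\leq M^2\|u\|_2^2$.

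\smallskip\noindent{\it Step 6. The $\ell^4$ norm.}
Fix $x$ and put $f=|g_x|^2$. For $Z=X_s$ or $Z=Y$ let $I^Z=\lambda^2\|1_Zf\|_2^2$, and let $J=I^{X_s}+\theta^4$. By (4.1) and Hoeffding's inequality for the closing times, $c_01_Z\leq C\varrho$, where $\varrho=e^{-s}+1/M$ or $\varrho=1/M$ respectively.

By (4.11), $c_sf=c_0\tilde f+O(M\theta_1\|f\|_2)$ in $\ell^2(X_s)$. Let $\bar f$ consist of the means of $\tilde f$ over cubes of side $\Lambda\ell$. Cauchy--Schwarz, (2.9) and Step 5 give
\[
\|1_Z(c_0\tilde f-m_0\bar f)\|_2^2\leq C\varrho\Lambda^3\|f\|_2^2,\qquad \|\bar f\|_\infty\leq CMn^{-1/2}\|f\|_2 .
\]
Since $\lambda^2\|f\|_1\leq C$ and $M(\lambda^2n)^{-1/2}\leq\theta^8$, we obtain
\[
\lambda^2\langle1_Zf,c_sf\rangle\leq C\delta J,\qquad\delta=\min(1,\Lambda^2\varrho^{1/2}). \tag{4.12}
\]
Put $\mathsf a_z=\lambda^4f_z\sum_{y\in Z}f_y|g_{zy}|^2$ and $\mathsf b_z=\lambda^6f_z^2\|g_z\|_4^4$. Then $\sum\mathsf a_z\leq C\delta J$ by (4.12), and $\sum\mathsf b_z\leq\theta^7$. When $z$ is closed, $I^Z$ increases by at most $C(\mathsf a_z+\mathsf b_z)$ plus a term linear in $t_z$, of size $O(\sqrt{J\mathsf a_z})$. The linear terms have total drift at most $CJ^{3/4}\lambda^{1/2}\|g\bar tg_x\|_4\leq C\theta^{1/2}J$. So this majorant of the increment has drift $O(\delta J)$, and its squares sum to $O(\delta J^2)$.

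For $Z=X_s$ it follows that $J^j\exp(-C_j\int\delta)$ is a supermartingale for each $j$. Also $\int\delta\leq C\log\Lambda$. Taking $j$ large and then $\varepsilon$ small, we get $J\leq M^{1/10}\theta^4$ with high probability. This improves the second half of (4.4). For $Z=Y$ and $x\in Y$, (4.2) and Freedman's inequality now give
\[
I^Y\leq2M^{-1/2}\theta^4+C\Lambda M^{-1/4+1/10}\theta^4\log^2N\leq M^{-1/8}\theta^4 .
\]
This completes (G5).
\end{proof}

\section{The averaged operator}

Fix a small constant $e_0>0$. Given a small $E>0$, choose a dyadic $r$ with $e_0/4<Er^2\leq e_0$, and set $\lambda=r^{-d}$. In Sections 5--7, $N$ lies between two fixed positive powers of $r$, and we work on a torus of polynomial side at least $\lambda^{-10}$. We write $F\prec F'$ if, for each $\epsilon>0$, $|F|\leq r^\epsilon F'$ outside an event of negligible probability.

Let $\chi u$ consist of the sums of $r^{-d/2}u$ over blocks of side $r$, so that $\chi\chi^*=1$. The torus $\T$ is now the lattice of blocks, and an edge $e$ is located at its block $\bar e$. Define
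\[
\begin{gathered}
\cR=(L-E+r^{-2}\chi^*\chi)^{-1},\qquad H=r^{-2}\chi\cR\chi^*,\\
\vp_e=r^{d/2-1}\chi\cR\nabla^*\delta_e,\qquad\Gamma=\nabla\cR\nabla^*.
\end{gathered}\tag{5.1}
\]
Then $\partial H/\partial a_e=-\lambda\vp_e\vp_e^T$, and
\[
(L-E)^{-1}=\cR+r^{-2}\cR\chi^*(1-H)^{-1}\chi\cR. \tag{5.2}
\]
By the Poincar\'e inequality in blocks, $\cR^{-1}\geq c(-\Delta+r^{-2})$. The Combes--Thomas argument shows that $r^{-2}\cR$, $r^{-1}\nabla\cR$ and $\Gamma$ have norm at most $Ce^{-c|x-y|}$ between blocks $x,y$. In particular $H$ is {\it local}. By this we mean that, up to negligible errors, it is banded of width $\log^Cr$, and its row $x$ is a translation covariant function of i.i.d.\ block variables within $\log^Cr$ of $x$. We ignore such errors.

We will use the matrix Efron--Stein inequality \cite{PMT}. If $F$ is a Hermitian matrix function of independent variables and $F^z$ results from resampling the $z$-th one, then
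\[
\E\operatorname{tr}(F-\E F)^{2j}\leq C_j\,\E\operatorname{tr}\Big(\sum_z(F-F^z)^2\Big)^j. \tag{5.3}
\]
Other matrices are treated by Hermitian dilation. We identify convolution operators with their symbols, and put
\[
h=1-\E H,\qquad\cF=\{k:h(k)=0\},\qquad|\vp_e|_*=\sum_x(1+|x-\bar e|)|\vp_e(x)| .
\]

\begin{lemma}
The function $h$ is smooth, uniformly in $r$. It vanishes to first order on $\cF$, which is a small smooth perturbation of a sphere. Moreover
\[
\vp_e(x)\prec1,\qquad\Gamma_{ef}\prec(1+|e-f|)^{-d},\qquad(H-\E H)_{xy}\prec\lambda^{1/2}, \tag{5.4}
\]
where $|e-f|$ is measured in the original lattice. On average over the edges of a block, $\E|\vp_e|_*^4\leq C$, and $\E|\hat\vp_e(k)|^2\geq c$ for $k\in\cF$.
\end{lemma}

\begin{proof}
By locality we may work on $\Z^d$. The rescaled resolvents of $L$ converge to those of $-\bar a\Delta$ for a constant $\bar a>0$ \cite{Ku}. So if $Er^2\to e_1$, then $h\to(1+f)^{-1}$, where
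\[
f(k)=\sum_{j\in\Z^d}\frac{|\hat1_{[0,1]^d}(k+2\pi j)|^2}{\bar a|k+2\pi j|^2-e_1}.
\]
The kernels decay exponentially, uniformly in $r$, so all derivatives converge. This proves the claims on $h$.

The heat kernel upper bound \cite{De} gives
\[
(L+r^{-2})^{-1}(x,y)\leq C(1+|x-y|)^{2-d}e^{-c|x-y|/r}.
\]
The same bound holds for $\cR$: iterate the resolvent identity $d$ times on each side, and use the Combes--Thomas bound in the middle. By \cite[Theorem 1]{MO}, all $L^j(\Omega)$ norms of $\nabla L^{-1}(e,x)$ and $\nabla L^{-1}\nabla^*(e,f)$ are at most $C_j(1+|e-x|)^{1-d}$ and $C_j(1+|e-f|)^{-d}$. With $V=E-r^{-2}\chi^*\chi$ we have
\[
\nabla\cR=\nabla L^{-1}(1+V\cR),\qquad\Gamma=\nabla L^{-1}\nabla^*+\nabla L^{-1}(V+V\cR V)L^{-1}\nabla^* .
\]
Hence all moments of $\vp_e(x)$ are bounded, and the last term has $L^j$ norms $O(r^{-2}(1+|e-f|)^{2-d})$. As $\Gamma$ is negligible beyond $r\log^2r$, the first two bounds in (5.4) follow. The third follows from (5.3).

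The mean of $|\vp_e(x)|^2$ over a block is at most $Ce^{-c|x-\bar e|}$, and interpolation gives the bound on $|\vp_e|_*$. Finally,
\[
\lambda\sum_e\vp_e\vp_e^T\geq r^{-2}\chi\cR L\cR\chi^*\geq H-H^2+Er^2H^2 .
\]
On $\cF$ the expectation of the right side is $Er^2+o(1)$.
\end{proof}

Suppose the conductances have been revealed outside a set $X$ of edges, those on $X$ being still i.i.d. Assume that $N\leq r^{6d/5}$ and that $X$ is $s$-separated, with
\[
s=\min(N^{0.9/d},\,r\log^2r).
\]
By (5.4), the off-diagonal part $\Gamma^\circ$ of $\Gamma$ on $X$ has rows of $\ell^1$ norm $\prec s^{-d}$. From now on $\vp_x$, $\Gamma$ and $H^0$ are computed with conductance $1$ on $X$. If $b=a-1$ on $X$, then
\[
\begin{gathered}
H=H^0-\lambda\Phi T\Phi^T,\\
T=b(1+\Gamma b)^{-1}=\sum_{j\geq0}\tau(-\Gamma^\circ\tau)^j,\qquad\tau_x=\frac{b_x}{1+\Gamma_{xx}b_x}.
\end{gathered}\tag{5.5}
\]
Here $1+\Gamma_{xx}b_x\asymp1$, being a ratio of two values of $\Gamma_{xx}$. The same expansion, started from the true field, shows that our bounds on $\vp_x$ and $\Gamma^\circ$ hold for all values on $X$. It also shows that changing $a_x$ multiplies $\vp_x$ by a scalar $\asymp1$, while changing the other values on $X$ changes $\vp_x$ and $\Gamma_{xx}$ by $\prec s^{-d}$.

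Let $\E_X$ average over the conductances on $X$. We consider the system
\[
A=1-\E_XH+\sum_{x\in X}\zeta_x\vp_x\vp_x^T,\qquad\xi_x=\lambda(\tau_x-\E_X\tau_x), \tag{5.6}
\]
with $|\zeta_x|\leq C\lambda^2$ and $\gamma_x\geq c\lambda^2$. The set $X$ will be chosen by a local rule, and will satisfy
\[
\E\,\Phi\Phi^T\geq c(N\lambda)^{-1}\quad\text{on }\{|h|\leq c\}. \tag{5.7}
\]
Let $\Theta=(h^2+\lambda^2)^{-1/4}$. The Stein--Tomas theorem bounds the extension operator of a compact hypersurface with nonzero Gaussian curvature from $L^2$ to $L^{2(d+1)/(d-1)}$. Since $d\geq3$, integrating over the level sets of $h$ gives
\[
\|\Theta\|_{2\to\infty}\leq\|\Theta\|_{2\to4}\prec1,\qquad\|\Theta\|^2\leq\lambda^{-1}. \tag{5.8}
\]

\begin{lemma}
(i) If $W$ is local and centered, with entries $\prec\omega$, then $\|\Theta W\Theta\|\prec\omega\lambda^{-1/2}$.

(ii) For $A$ as in (5.6), and uniformly in $\psi$,
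\[
\|\Theta^{-1}\psi\|_2^2\prec N|\Im\langle\psi,A\psi\rangle|+\|\Theta A\psi\|_2^2,\qquad\|\Theta^{-1}A^{-1}\Theta^{-1}\|\prec N. \tag{5.9}
\]
The same holds for any $A'$ with $\|\Theta(A'-A)\Theta\|\leq N^{-5/4}$.
\end{lemma}

\begin{proof}
(i) By (5.8), $\sum_z(\Theta(W-W^z)\Theta)^2\prec\omega^2\Theta^2$. Apply (5.3).

(ii) Define $\Theta_1$ with $\lambda_1=r^\epsilon\lambda$ in place of $\lambda$. The proof of (i) and the bound $\lambda^2\|\Phi\|^2\prec\lambda s^{-d}$ give $\|\Theta_1(A-h)\Theta_1\|=o(1)$. Hence
\[
\|\Theta_1^{-1}\psi\|_2^2=\|\Theta_1(h+i\lambda_1)\psi\|_2^2\leq C\|\Theta_1A\psi\|_2^2+C\lambda_1\|1_{\{|h|\leq c\}}\psi\|_2^2 .
\]
By (5.7) the last term is at most $Cr^\epsilon N\lambda^2\langle\psi,\E\Phi\Phi^T\psi\rangle$. By (i), dropping this expectation costs $\prec r^\epsilon N\lambda^{1/2}s^{-d}\|\Theta^{-1}\psi\|_2^2$, which is absorbed on the left. Finally $\lambda^2\Phi\Phi^T\leq-C\Im A$. This proves the first inequality, and the other assertions follow from it.
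\end{proof}

\section{The first scale}

Take $N=r^\kappa$, with $\kappa>0$ small in terms of $d$. Mark edges independently with probability $1/N$. Call a marked edge a candidate if there is no other mark within distance $s$. Compute local truncations of the $\vp_x$ with conductance $1$ on all candidates, and put
\[
G^0_x=\int\frac{|\hat\vp_x(k)|^2}{h(k)-i0}\,dk,\qquad\Im G_x^0=\int_\cF|\hat\vp_x|^2d\mu,\qquad d\mu=\pi\delta(h)\,dk, \tag{6.1}
\]
where $dk$ is normalized. Let $X$ consist of the candidates with $|\vp_x|_*\leq K_0$ and $\Im G^0_x\geq1/K_1$, and reveal all other edges.

By Lemma 6, the first condition removes little of $\E|\hat\vp_x(k)|^2$ if $K_0$ is large. It makes $\hat\vp_x$ Lipschitz, so the second condition removes little if $K_1$ is large. Thus (5.7) holds. Put $\zeta_x=-G_x^0\,\E_X\xi_x^2$.

\begin{lemma}
With high probability the system (5.6) is good, with $K$ independent of $r$ and
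\[
\theta=N^{-1/100},\quad\Lambda=r^{o(1)},\quad\ell=\lambda^{-1}N^{1/2}r^{o(1)},\quad n\asymp\ell^d/(N\lambda).
\]
Moreover $|G_{xx}|\leq C$ and $|G_{xy}|\leq\lambda^{-1/10}$.
\end{lemma}

\begin{proof}
Condition (G2) holds by concentration for sums with short range dependence. Write $F\lessapprox F'$ for $F\prec N^CF'$, with $C$ independent of $\kappa$. Exponents $c$ in $\lambda^c$ are also independent of $\kappa$, so such a factor beats all these losses. Let
\[
W=\E H-\E_XH,\qquad Z=\E\,\Phi\zeta\Phi^T-i\lambda^2,\qquad\hat A=h+W+Z,\qquad\cG=\hat A^{-1}.
\]
By Lemma 7, $\|\Theta(A-\hat A)\Theta\|\prec\lambda^{1/2}$. By (5.9), the resolvent series transfers the estimates below from $\hat A$ to $A$ with errors $O(\lambda^c)$. The range is transferred by truncating that series. Since $\|\cG\|\leq\lambda^{-2}$, exceptional events do not affect expectations.

\smallskip\noindent{\it Step 1. Concentration.}
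By (5.8) and (5.9),
\[
\|\cG\|_{4/3\to4}\lessapprox1,\qquad\|\cG\|_{4/3\to2}=\|\cG\|_{2\to4}\lessapprox\lambda^{-1/2},\qquad\|\cG\|\lessapprox\lambda^{-1}. \tag{6.2}
\]
These bounds persist if $W$ is changed by $\prec\lambda^{1/2}$ near one site $z$. Such a change adds to $\cG$ a sum of $r^{o(1)}$ terms $\cG_{\cdot z'}\cG_{z''\cdot}$, with $z',z''$ near $z$ and coefficients $\prec\lambda^{1/2}$. For deterministic $f$, the sum in (5.3) for $\langle f,\cG\delta_x\rangle$ is therefore $\lessapprox\lambda\|\cG^*f\|_4^2\|\cG\delta_x\|_4^2$. Hence
\[
\langle f,(\cG-\E\cG)\delta_x\rangle\lessapprox\min(\lambda^{1/2}\|f\|_1,\|f\|_2). \tag{6.3}
\]
Let $\cK B=\cG^*B\cG$ and $\cK'B=\cG B\cG$, compressed to the banded matrices with the Hilbert--Schmidt norm. Between two fixed diagonals, each is an entrywise product of two shifted resolvents. Resampling changes it by terms $\lambda^{1/2}[\cG_{\cdot z'}]\cG[\cG_{z''\cdot}]$, up to shifts and conjugations, with the old or the new resolvent in the middle. By (6.2), $\|[\cG_{\cdot z}]\cG\|^2\lessapprox\lambda^{-1}$ and $\sum_z|\cG_{xz}|^2\lessapprox\lambda^{-1}$. So (5.3) gives
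\[
\lambda\|\cK-\E\cK\|+\lambda\|\cK'-\E\cK'\|\lessapprox\lambda^{1/2}. \tag{6.4}
\]

\noindent{\it Step 2. One resolvent.}
For a smooth function $F$ of $W$,
\[
\E[W_{xy}F]=\sum_{x',y'}\E[W_{xy}W_{x'y'}]\,\E\,\partial_{x'y'}F+O\big(\lambda^{3/2}r^{o(1)}\E\sup|\partial^2F|\big). \tag{6.5}
\]
The derivatives are in entries near $x$, and the supremum is over changes as in Step 1. To see this, expand $F$ about the matrix in which the entries near $x$ are set to zero; that matrix is independent of $W_{xy}$. In the linear term, delete a larger neighbourhood, factor the expectation, and restore the entries.

Let $\cS(B)=\E[WBW]$, with $B$ held fixed. Apply (6.5) to $\E\langle f,W\cG f'\rangle$. The main term is $-\E\langle f,\cS(\cG)\cG f'\rangle$. By Cauchy--Schwarz in $x$, the error is $\lessapprox\lambda^{3/2}\|f\|_2\|\cG f'\|_2$. By (6.3), replacing $\cS(\cG)$ by $\cS(\E\cG)$ has the same cost. Hence, as symbols,
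\[
\E\cG=\cM\big(1+O(N^C\lambda^{1/2})\big),\qquad\cM=\big(h+Z-\cS(\E\cG)\big)^{-1}. \tag{6.6}
\]
The symbol $Z-\cS(\E\cG)$ and its derivatives are $\lessapprox\lambda$. Near $\cF$ its imaginary part is at most $-c\lambda/N$, by (5.7) and positivity of $\cS$. Freeze this symbol along the normals to $\cF$ and integrate along them. We find that the entries of $\cM$ in the band, and so those of $\cG$, equal those of $(h-i0)^{-1}$ up to $O(\lambda^c)$.

Thus $G_{xx}=G^0_x+O(\lambda^c)$, which gives (G1). Since $\E t_x=-\zeta_x-G_{xx}\E\xi_x^2+O(\lambda^3)$, it also gives (G6). By (6.2), $|G_{xy}|\lessapprox1$ and $\lambda^2\|g_x\|_4^4\lessapprox\lambda$.

\smallskip\noindent{\it Step 3. The collision operator.}
On convolution operators, $\cS b(k)=\lambda\int\Sigma(k,k')b(k')dk'$, where
\[
\lambda\Sigma(k,k')=|\T|\,\E|\langle e_k,We_{k'}\rangle|^2
\]
and the $e_k$ are normalized plane waves. The kernel $\Sigma$ is symmetric and nonnegative, and is a trigonometric polynomial of degree and size at most $r^{o(1)}$.

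We claim that $\Sigma(k,k)\geq c$ on $\cF$. The entries of $H-\E_XH$ are $\prec(\lambda/N)^{1/2}$, so we may replace $W$ by $H-\E H$. For $F=\langle e_k,He_k\rangle$, the formula for $\partial H/\partial a_e$ and Lemma 6 give
\[
\operatorname{Var}F\geq\sum_e\operatorname{Var}\E[F|a_e]\geq c\lambda^2\sum_e\big(\E|\langle e_k,\vp_e\rangle|^2\big)^2\geq c\lambda/|\T| ,
\]
as claimed. So $\Sigma\geq c$ within distance $r^{-o(1)}$ of the diagonal of $\cF$.

Write $\Sigma f=\int\Sigma(\cdot,k')f(k')d\mu(k')$, and let $\mathcal C=[\Sigma1]-\Sigma$ on $L^2(\mu)$. Since $\cF$ is connected, chaining shows that $\mathcal C\geq r^{-o(1)}$ on functions of mean zero. On $\cF$,
\[
-\lambda^{-1}\Im\cM^{-1}=\Sigma1+\bar\gamma/N+O(\lambda^c),\qquad c\leq\bar\gamma:=-N\lambda^{-1}\Im Z\prec1.
\]
Together with Step 2, this gives $|\cM|\prec(|h|+\lambda)^{-1}$.

\smallskip\noindent{\it Step 4. Two resolvents.}
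Let $w\geq1$ be polynomial, with $|\nabla\log w|\leq\lambda N^{-1/2}$. By the Combes--Thomas argument, conjugation by $w$ or $\sqrt w$ preserves the bounds $\|\cM\|\prec\lambda^{-1}$ and $\|\cM\delta_y\|_2\prec\lambda^{-1/2}$. Let $B$ be deterministic and banded, with $|B_{yy'}|\leq w(y)$. Put $\psi=\cG\delta_x$, $\psi'=\cG\delta_{x'}$ and $\mathcal TB=\cS(\cM^*B\cM)$. Then
\[
\begin{aligned}
\E\langle\psi',(B-\mathcal TB)\psi\rangle={}&\langle\E\psi',B\cM\delta_x\rangle\\
&+O(N^C\lambda^{1/2})\,\E\big(\|\sqrt w\psi\|_2^2+\|\sqrt w\psi'\|_2^2\big).
\end{aligned}\tag{6.7}
\]
Indeed, insert $\psi=\cM\delta_x-\cM(W+\cS(\E\cG))\psi$ in $\E\langle\psi',B\psi\rangle$ and use (6.5). The derivative of $\psi$ cancels $\cS(\E\cG)$, as in Step 2. The derivative of $\psi'$ gives $\cS(\cG^*B\cM)$. By (6.3) and (6.6), this differs from $\mathcal TB$ by entries $\lessapprox\lambda^{1/2}w$. If $|\cdot|_y$ denotes the maximum near $y$, the remainders in (6.5) add up to
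\[
\lessapprox\lambda^{3/2}\sum_y\big(|\cM^*B^*\psi'|_y+\lambda^{-1}w(y)|\psi'|_y\big)|\psi|_y .
\]
Cauchy--Schwarz gives (6.7). The same identity holds with all complex conjugations omitted.

For $|p|\leq\lambda^{3/4}$ put $\tilde p=p/(2\lambda)$. Linearize $h$, freeze the other symbols along the normals to $\cF$, and integrate along them by residues. For smooth $f$ with derivatives $\lessapprox1$ this gives
\[
\lambda\int\overline{\cM(k+p)}\cM(k)f\,dk=\int_\cF\frac{f\,d\mu}{\Sigma1+\bar\gamma/N-i\tilde p\cdot\nabla h}+O(\lambda^c). \tag{6.8}
\]
Without the conjugation both poles lie on the same side, and the integral is $O(\lambda^c)$. For $|p|>\lambda^{3/4}$ both integrals are $O(\lambda^c)$, because $\mu\{|h(\cdot+p)|\leq\delta\}\leq C(\delta/|p|)^{1/2}$ by curvature.

\smallskip\noindent{\it Step 5. The range.}
Let $\varkappa=r^{-\epsilon}\lambda N^{-1/2}$. Choose $w\asymp\min(e^{c\varkappa|x|},r^j)$ such that $f=\nabla\log w$ satisfies $|f|\leq\varkappa$ and $|\nabla f|\leq\varkappa^2$. Put $\psi_w=\sqrt w\,\cG\delta_0$. Commuting $\sqrt w$ with $\hat A$ gives
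\[
\hat A\psi_w=\sqrt{w(0)}\,\delta_0-\tfrac i2(f\cdot\nabla h)\psi_w+O(\varkappa\lambda^{1/3}\|\psi_w\|_2).
\]
Since $\int\nabla h\,d\mu=0$, we may define the symbol $b=\nabla h+\Sigma\,\mathcal C^{-1}\nabla h$. By (6.8) with $p=0$, $b-\mathcal Tb-\nabla h\prec1/N$.

Apply (6.7) to $B=wf\cdot b$. Commuting $wf$ through $\mathcal T$ costs $\prec w\varkappa^2/\lambda$, by the weighted bounds on $\cM$. Therefore
\[
\big|\E\Im\langle\psi_w,\hat A\psi_w\rangle\big|\prec r^C+(\varkappa^2/\lambda+\varkappa/N)\,\E\|\psi_w\|_2^2,
\]
with $C$ independent of $j$. The imaginary part has a fixed sign, so (5.9) yields
\[
\lambda\,\E\|\psi_w\|_2^2\prec r^C+(N\varkappa^2/\lambda+\varkappa)\,\E\|\psi_w\|_2^2 .
\]
The last term is absorbed on the left. As $j$ and $\epsilon$ are arbitrary, Lemma 1 shows that the inverse has range $r^{o(1)}\lambda^{-1}N^{1/2}$. This is (G3).

\smallskip\noindent{\it Step 6. The network.}
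By translation invariance, $\E\cK$ acts separately on the matrices $e^{ip\cdot x}b(k)$ for each $p$. If $|p|>\lambda^{3/4}$, Step 4 shows that $\lambda\E\cK$ is $O(\lambda^c)$ on them. The same holds for $\lambda\E\cK'$ at all $p$. With (6.4) this gives $\|q\|\leq\lambda^c$ and completes (G5).

For $|p|\leq\lambda^{3/4}$ let $\mathcal B=\bar\gamma/N+\mathcal C-i\tilde p\cdot\nabla h$ on $L^2(\mu)$. Apply (6.7), with $w=1$, to $B=e^{ip\cdot x}(b+\Sigma\mathcal B^{-1}b)$. By (6.8), $B-\mathcal TB=e^{ip\cdot x}b+O(\lambda^c)$. Hence the form of $\lambda\E\cK$ at momentum $p$ is $\langle b',\mathcal B^{-1}b\rangle_\mu+O(\lambda^c)$.

Let $\Pi$ be the projection on constants and $\gamma_*=\Pi\bar\gamma$. Let $\mathsf D(\tilde p)$ be the mean of $(\tilde p\cdot\nabla h)\,\mathcal C^{-1}(\tilde p\cdot\nabla h)$, so that $\mathsf D(\tilde p)=r^{o(1)}|\tilde p|^2$. Then
\[
\Big\|N^{-1}\mathcal B^{-1}-\frac{\Pi}{\gamma_*+N\mathsf D(\tilde p)}\Big\|\prec N^{-1/3}. \tag{6.9}
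\]
For $|\tilde p|\leq N^{-1/3}$ this follows from the Schur complement formula. The complement on constants is $\gamma_*/N+\mathsf D(\tilde p)$, with an error $\prec|\tilde p|^3+|\tilde p|/N+N^{-2}$. For larger $\tilde p$ both terms in (6.9) are small. Indeed, if $u=\mathcal Bf$ and $f^\perp=f-\Pi f$, then
\[
\|f^\perp\|^2\prec\|u\|\|f\|,\qquad|\tilde p|\,\|\Pi f\|\prec\|u\|+(1+|\tilde p|)\|f^\perp\|+\|f\|/N,
\]
so $\|f\|\prec N^{2/3}\|u\|$.

Off the diagonal, $c_{xy}=\lambda^{-2}\langle B_x,\cK B_y\rangle$ with $B_x=\gamma_x\vp_x\vp_x^T$. The map $u\mapsto\sum u_xB_x$ has squared norm $\prec\lambda^3/N$. From (6.4) and (6.9) we obtain
\[
\|c-\bar c\|\prec N^{-1/3},\qquad\bar c_{xy}=\text{const}\cdot m_x^0m_y^0\,\mathsf k(x-y),
\]
where $m^0_x=\lambda^{-2}\gamma_x\Im G^0_x=m_x+O(\lambda^c)$. Here $\mathsf k$ is obtained by integrating over unit cubes the probability density with Fourier transform $(1+N\mathsf D(\tilde p)/\gamma_*)^{-1}$.

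The sums $\sum_ym^0_y\mathsf k(x-y)$ concentrate at their common mean. So $\bar c1$ is a constant multiple of $m$, up to $O(\lambda^c)$. Testing $c-\bar c$ on the function $1$ identifies the constant and gives $\|(c-\bar c)1\|_\infty\prec N^{-1/3}$. Choose a dyadic $\ell$ comparable to the shortest decay length of $\mathsf k$. Then $\bar c_{xy}\geq r^{-o(1)}/n$ for $x\sim y$, so $\bar c$ satisfies (G4). By Lemma 2, so does $c$.
\end{proof}

\section{Removal of the near field}

Put $\beta=10^5d^2$ and $p_0=3\beta d$. Given $N$, let $R$ be the dyadic number in $[N^{5d},2N^{5d})$. A {\it construction at scale $N$} is a rule which produces a field $\sigma$, as in (2.6), from i.i.d.\ variables $U$ attached to the sites, with the following properties.
\begin{itemize}
\item[(C1)] The rule is covariant under $R\Z^d$, and $\sigma_e$ depends only on $U$ within $R$ of $e$.
\item[(C2)] Giving fresh independent values to the leads produces the i.i.d.\ field $a$. The leads lie in a Bernoulli set of density $1/N$ which is independent of $a$.
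\item[(C3)] On the torus of side $16R$, the system (2.6) is good with probability at least $1-R^{-p_0}$. Here $\theta=N^{-1/1000}$, $N^{1/2}\leq\ell\leq N^2$ and $n\geq c\ell^d/N$.
\end{itemize}
Some of our rules refer to $A^{-1}$. To make them local, we always replace $A^{-1}\delta_x$ by a least squares solution of $Au=\delta_x$ supported within $N\ell$ of $x$. Under (G3) the error is negligible. An adjustment which would make $\gamma_x\leq0$ is skipped.

\begin{lemma}
For small $E$ there is a construction at a scale $N\in[r^d,r^{6d/5}]$.
\end{lemma}

\begin{proof}
Start from Lemma 8, and repeat the following as long as $s<r\log^2r$. Let $s'$ be the separation belonging to $N'$. Choose $Y$ by Lemma 4 with $k_{xy}=1$ for $x\neq y$ within distance $s'$, and $k_{xy}=0$ otherwise. This rule is local, $Y$ is $s'$-separated, and each lead survives with probability at least $1/(2M)$. So (5.7) persists. Condition (4.2) follows from Bernstein's inequality, since $\lambda^2|g_{xy}|^4\leq C\lambda^{8/5}$. Lemma 5 gives an almost good system with matrix $A'$.

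We compare $A'$ with the matrix $A''$ defined by (5.6) for the set $Y$, with the same $\zeta_x$. By (5.5), $A''-A'$ is the sum of two terms. The first is
\[
\lambda\Phi\big((\E_Y-\E_X)(T-\tau)\big)\Phi^T, \tag{7.1}
\]
which is local and centered. Changing one conductance changes the entries of $T-\tau$ by $\prec s^{-d}$ in total, and a block contains $\prec(r/s)^d$ leads. By bounded differences, the entries of (7.1) are $\prec\lambda^{1/2}s^{-3d/2}$. The second term comes from recomputing the $\vp_x$, and has norm $\prec\lambda s^{-2d}$. By Lemma 7,
\[
\|\Theta(A''-A')\Theta\|\prec s^{-3d/2}=N^{-1.35}. \tag{7.2}
\]
The point is that this is much smaller than the absorption $1/N'$.

So (5.9) holds for both matrices, with $N'$ in place of $N$. It gives
\[
\|\Theta^{-1}(A')^{-1}\vp_x\|_2+\lambda\|\Theta^{-1}(A')^{-1}\Phi\|\prec(N')^{1/2}.
\]
Recomputing the vectors changes $\Theta\vp_x$ and $\lambda\Theta\Phi$ by $\prec s^{-d}$. By the resolvent series, the two systems are $N^{-1/5}$-close and the second satisfies (G3). The $\xi_x$ also change, by centered amounts $\prec\lambda s^{-d}$. As $t=v-vtG_{xx}$ and $|G_{xx}|\leq C$, this changes $\E t_x$ by $\prec\lambda^2s^{-d}$. Lemma 3 now gives a good system of the form (5.6) at scale $N'$. The bounds on $\zeta_x$, $G_{xx}$ and $G_{xy}$ persist.

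After a bounded number of steps, $s=r\log^2r$ and $\Gamma^\circ$ is negligible. Define the complex conductance $\sigma_x$ by $\lambda(\tau_x(\sigma_x)-\E_X\tau_x)=\zeta_x$. It lies within $O(\lambda)$ of $[a_-,1]$, so $\rho_x=(1+(\sigma_x-1)\Gamma_{xx})^{-1}$ has modulus $\asymp1$. By (5.5), the matrix (5.6) is $1-H(\sigma)$, up to a negligible error. By (5.2), the quantities of the system (2.6) are then
\[
\tilde G=\lambda^{-1}\Gamma\rho+\rho G\rho,\qquad\tilde\gamma=|\rho|^{-2}\gamma,\qquad\tilde t=\rho^{-2}t .
\]
The network $c$ is unchanged, and (5.2) also transfers the range. So (2.6) is good, with cells of side $r\ell$ and with $K$ multiplied by a constant. We fix $\alpha$ for this larger $K$ from the outset. No conductance was inspected before its edge was closed, which gives (C2).
\end{proof}

\section{Rare regions}

A construction fails on a set of regions of positive density. We will replace each of them by a harmless one, and restore it at a much later scale, where it is a perturbation of small rank.

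\begin{lemma}
Let the system (2.6) be good with $\theta=N^{-1/100}$, and fix $D_1$. Let $B$ be a set of edges covered by a bounded number of balls of radius $\ell$, and assume $|B|,\lambda^{-1}\leq\theta^{-1/100}$. One can successively close $O(\theta^{-2/5})$ leads, including those in $B$ and each chosen before its value is seen, so that the following holds with high probability.

Change the conductances on $B$ to any values in $[a_-,1]$. If the resulting matrix satisfies $\|(A'_Q)^{-1}\|\leq N^{D_1}$ for its restrictions to all cubes $Q$ of side at most $S/2$, then the new system is almost good with $\theta=N^{-1/1000}$.
\end{lemma}

\begin{proof}
We have $|g_{xy}|\leq\theta^{0.99}$. Closing any set $Z$ of $O(\theta^{-2/5})$ leads subtracts $A^{-1}\Phi_ZT_Z\Phi_Z^TA^{-1}$ from $A^{-1}$, where $T_Z=(t^{-1}+g_{ZZ})^{-1}$ has norm $O(\lambda)$ by the Neumann series. Also $\|\Im G_{ZZ}\|\leq C$, so $\|G_{XZ}\|\leq C/\lambda$ by (2.2). Three facts follow.
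\begin{itemize}
\item The matrix $G$ on the remaining leads is $\theta^{3/4}$-close to what it was.
\item Condition (G3) persists, by truncation of the series and Lemma 1.
\item The quadratic form $\Im A^{-1}$ increases at most by a constant factor.
\end{itemize}

Close the leads in $B$. For $\phi\in\mathbb R^B$ put $G_{x\phi}=\vp_x^TA^{-1}\Phi_B\phi$ and
\[
\|\phi\|^2=\langle\phi,(\Im G_{BB}+N^{-D_2})\phi\rangle, \tag{8.1}
\]
with $D_2$ large in terms of $D_1$. As long as there are a lead $y$ and a vector $\phi$ with $\|\phi\|=1$ and $|G_{y\phi}|\geq\theta^{1/6}$, close $y$.

Closing $y$ divides $G_{y\phi}$ by $u(\xi_y)=1+v_yG_{yy}$. Now $u(\xi)/u(\xi')=1+(\xi-\xi')G'_{yy}$, where $G'_{yy}$ is the entry after closing with the value $\xi'$. By (2.2), $\Im G'_{yy}\asymp m_y\asymp1$. So two values $\xi,\xi'$ at distance $c\lambda$ give arguments differing by at least $c'\lambda$ modulo $\pi$. Hence, with conditional probability at least $c$, the closing is a {\it success}, meaning that afterwards $|\Im G_{y\phi}|\geq c\lambda\theta^{1/6}$.

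Consider the first $\theta^{-2/5}$ closings. Later ones among them change $G_{y\phi}$ by $O(\theta^{3/4})$ and keep $\|\phi\|\leq C$. At the end, use the semi-inner product $\Im A^{-1}$. Each successful $\vp_y$ has a projection of norm at least $c\lambda\theta^{1/6}$ on the range of $\Phi_B$. The Gram matrix of these $\vp_y$ has bounded norm. So there are at most $C|B|\lambda^{-2}\theta^{-1/3}\leq\theta^{-0.37}$ successes. With high probability the procedure therefore stops within $\theta^{-2/5}$ closings.

At that point $\eta_x:=\sup_{\|\phi\|=1}|G_{x\phi}|\leq\theta^{1/6}$ for all leads. By (2.2), $\sum\gamma_x\eta_x^2\leq|B|$.

Now change the conductances on $B$. Let $\ell_1$ be the current range of $A^{-1}$. Given a site $x$, choose a cube $Q$ centered at $x$, of side $O(\ell_1)$, whose outer layer of width $5\ell_1$ avoids $B$ and $x$. Let $u=(A'_Q)^{-1}\delta_x$, extended by zero. Then $Au$ is supported on $x$, the endpoints of $B$ and $\partial Q$. So $u$ is negligible in the middle of the layer. Cut it off there and apply Lemma 1. This gives (G3) for $A'$, with a polynomial factor depending only on $D_1$.

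We have $G'-G=-G_{XB}TG_{BX}$, where $T=b-bG'_{BB}b$ and $b$ is the real change of coefficients. Thus $\|T\|\leq N^{D_2}$ and $-\Im T=T^*\Im G_{BB}\,T$. These two facts show that $T$, multiplied on both sides by $(\Im G_{BB}+N^{-D_2})^{1/2}$, has bounded norm. Hence $|G'_{xy}-G_{xy}|\leq C\eta_x\eta_y$. Altogether, on the remaining leads $G'$ is $\theta^{1/7}$-close to the original $G$.

Finally, extend a function on the remaining leads to the closed set $Z$ by its cell means. In the original network, the bonds meeting $Z$ then have energy at most $|Z|\Lambda^C\max c_{xy}\,\cD^w\leq\theta\cD^w$. So deleting $Z$ preserves (G2) and (G4). The proof of Lemma 3(i) applies with $\theta^{1/10}$ in place of $\theta$.
\end{proof}

Fix a large $D_0$. Call $E$ {\it nonresonant} if, for every dyadic $S\geq r$,
\[
\mathbb P\big(\operatorname{dist}(E,\operatorname{spec}L_Q)\leq S^{-D_0}\text{ for some cube }Q\subset[-S,S]^d\big)\leq S^{-2p_0}. \tag{8.2}
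\]

\begin{lemma}
Let $E$ be small and nonresonant. A construction at a scale $N\geq r^d$ yields one at a scale $N_+\in[N^\beta,N^{2\beta}]$.
\end{lemma}

\begin{proof}
Let $N_+$ be the first iterate of (4.3) beyond $N^\beta$. We analyze the rules below on the torus of side $16R_+$.

Say that $\sigma$ is good at $x\in R\Z^d$ if, within $2R$ of $x$, it agrees with a good system on the torus of side $16R$. This event depends on $U$ within $3R$ of $x$, and fails with probability at most $R^{-p_0}$.

If $\sigma$ is good at every $x$, the whole system is good. Indeed, truncated columns of the inverses of the local models give (G3) by Lemma 1. The entries of $G$ then agree with those of the models up to $O(e^{-N})$. This gives (G1), (G2), (G6) and, by decomposing $q$ into blocks, (G5). For (G4) let $R_0=\Lambda nN^2\ell\leq R/N$. In the model near $x_0$, use the weight $e^{-|x-x_0|/R_0}$ and replace $u$ by one of its local values beyond distance $R_0\log^2N$. Multiply the resulting inequality by $w(x_0)$, where $\log w$ has Lipschitz constant $1/(2R_0)$, and sum over $x_0$. The truncation errors are a negligible multiple of $\cD^w(u)$.

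Perform $j=13\beta$ rounds of resampling. In each round, resample $U$ within $3R$ of every $x$ at which the current field is not good. For the analysis, select in each round a maximal family of disjoint such balls. Distinct selected failures involve disjoint sets of samples. Given the position and round of a failure, there are boundedly many possibilities for the samples it involves. So the probability of $j$ or more selected failures is at most
\[
C(R_+^dR^{-p_0})^j\leq R_+^{-2p_0}.
\]
Otherwise the final field $\tilde\sigma$ is good everywhere. It differs from $\sigma$ on a set $B$ covered by $j$ balls of radius $10R$.

Apply Lemmas 4, 5 and 3(ii) repeatedly to $\tilde\sigma$, with fresh marks and values, up to scale $N_+$. By (4.3), $\theta$ has then reached $N_+^{-1/100}$. By the choice of $\beta$, Lemma 10 applies to $B$. After its closings, restore on $B$ the real values of $\sigma$, and give fresh values to the leads of $\sigma$ in $B$. Adjust by Lemma 3(ii), and call the result $\sigma_+$.

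To keep this rule local, run the procedure of Lemma 10 separately on each cluster of $B$, linking edges within distance $N_+\ell_+$. Skip it for clusters of diameter above $CN_+\ell_+$. Different clusters are orthogonal in (8.1) up to negligible errors, and each lead is close to at most one of them. So the conclusion is unaffected. The dependence range is $O(N_+^4)$, which gives (C1).

The field $\sigma_+$ arises from $\sigma$ by closing leads, each chosen before its value is seen. Every remaining lead carries all the marks. This gives (C2).

It remains to verify the hypothesis on $A'_Q$. Let $a$ be the completed field, and let $\|\psi\|_2=1$ and $\|A'_Q\psi\|_2=\delta$. Taking imaginary parts gives $\sum\gamma_x|\vp_x^T\psi|^2\leq\delta$. Since $L-E=A'+\Phi v\Phi^T$, it follows that
\[
\|(L_Q-E)\psi\|_2\leq\delta+C(\delta/\lambda)^{1/2}.
\]
By (8.2), the hypothesis holds with probability $1-O(R_+^{-2p_0})$, and $D_1$ depends only on $d$ and $D_0$. In particular, the polynomial exponents do not grow from one construction to the next. This proves (C3).
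\end{proof}

\section{Proof of the Theorem}

The constants are chosen in the order $K$, $\alpha$, $\kappa$, $D_0$, the other exponents $D$, and $\varepsilon$. Finally $E$ is taken small. By Lemmas 9 and 11, every small nonresonant $E$ admits constructions at scales $N\to\infty$.

Let $F_e(z)=\langle\nabla^*\delta_e,(L-z)^{-1}\nabla^*\delta_e\rangle$ and
\[
\mathcal A=\big\{E:\ \mathbb P\big(\Im F_e(E+i0)>0\big)>0\big\}.
\]

\begin{lemma}
Almost every small nonresonant $E$ belongs to $\mathcal A$.
\end{lemma}

\begin{proof}
For almost every $E$, the limit $F_e(E+i0)$ exists almost surely, and $\E\Im(L-E-i\eta)^{-1}(0,0)$ is bounded as $\eta\to0$. Suppose that such an $E$ is small and nonresonant, but $E\notin\mathcal A$. Constants may now depend on $E$.

Fix a small $\delta>0$. Take a construction at a large scale $N$, on the torus $\T$ of side $16R$, and put $\eta=\delta/N$. Since $R\gg1/\eta$, diagonal resolvent entries at $E+i\eta$ are the same as on $\Z^d$, up to negligible errors. Let $P$ be the spectral projection of $L$ on $[E-\eta,E+\eta]$. Then $\E\operatorname{rank}P\leq C\delta|\T|/N$.

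For all edges $x,y$ put $V_{xy}=\vp_x^T(1-P)(L-E)^{-1}\vp_y$. Then
\[
\sum_y|V_{xy}|^2\leq C\eta^{-1}\Im F_x(E+i\eta),
\]
and $\Im F_x(E+i\eta)\to0$ in probability. By (C2), the expected number of leads $x$ with $\sum_{y\in X\setminus x}|V_{xy}|^2>\delta$ is $o(|\T|/N)$.

We may thus fix a good realization in which $\operatorname{rank}P\leq C\delta|X|$, and in which this sum is at most $\delta$ on a set $X'$ of at least half the leads. From $(L-E)A^{-1}\Phi=\Phi(1+vG)$ we get, on $X$,
\[
G=V(1+vG)+\Phi^TPA^{-1}\Phi. \tag{9.1}
\]
Let $Z$ be the matrix with rows
\[
\frac{(1-V_{xx}v_x)G_{x\cdot}-V_{xx}\delta_x}{1+|V_{xx}|},\qquad x\in X'.
\]
Then $\|Z\|\leq C$. The coefficients of $G_{x\cdot}$ and $\delta_x$ cannot both be small,and $m_x\geq c$. So each row has norm at least $c$.

By (9.1), $Z$ is the sum of a matrix of rank at most $C\delta|X|$ and a matrix with rows of norm $O(\delta^{1/2})$. Hence
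\[
c|X|\leq\|Z\|_{HS}^2\leq C\delta|X|,
\]
which is a contradiction for small $\delta$.
\end{proof}

For $E\in\mathcal A$, ergodicity shows that almost surely $\Im F_e(E+i0)>0$ for some $e$. By Fubini's theorem, the essential support of the absolutely continuous spectrum almost surely contains almost all of $\mathcal A$.

The integral over $E$ of the left side of (8.2) is $O(S^{2d+1-D_0})$. So the resonant energies belonging to a given $r$ have measure $O(r^{2p_0+2d+1-D_0})$. Since $r\asymp E^{-1/2}$ and $D_0$ is arbitrary, this proves (ii).

Assume now that the law has a bounded density. We use spectral averaging \cite{SW}: for a self-adjoint operator $L_0$ and a vector $\phi\neq0$, the spectral measure of $\phi$ for $L_0+b\phi\phi^T$, integrated over $b\in\mathbb R$, is Lebesgue measure. For an interval $I\subset[E/2,\infty)$ it gives
\[
\E\operatorname{tr}1_I(L_Q)\leq\frac2E\,\E\operatorname{tr}L_Q1_I(L_Q)\leq\frac CE\,|Q|\,|I| .
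\]
So all small $E$ are nonresonant, and $\mathcal A$ has full measure in some interval $(0,E_0)$.

As a function of one conductance, $F_e(E+i0)$ is fractional linear. It is therefore either always real, or real for at most two values. The law has no atoms, so the event $\Im F_e(E+i0)>0$ is almost surely unchanged by resampling any one conductance. Its probability is then $0$ or $1$. Thus, almost surely, $\Im F_e(E+i0)>0$ for all $E\in(0,E_0)$ outside a null set $\mathcal Z$.

Fix such a field and resample $a_e$. By the rank one formula, the singular part of the new spectral measure of $\nabla^*\delta_e$ in $(0,E_0)$ is carried by $\mathcal Z$. By spectral averaging it vanishes almost surely. The vectors $\nabla^*\delta_e$ span a dense subspace of $\ell^2(\Z^d)$, and (i) follows. \qed

\end{document}
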